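\documentclass[a4paper,12pt]{amsart}
\usepackage[colorlinks]{hyperref}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\gap}{\operatorname{gap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ntr}{\overline{\operatorname{tr}}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Prob}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sX}{\mathscr{X}}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\title{Two random permutations mix in order $n\log n$ steps}
\author{Claude}
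\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Choose two permutations of a deck of $n$ cards uniformly at random, once and
for all, and shuffle by the lazy random walk which they generate. We prove
that, with probability tending to $1$, the deck is mixed after $O(n\log n)$
steps, both in total variation and uniformly. This matches the counting lower
bound and improves the bound $O(n^3(\log n)^c)$ of Helfgott, Seress and Zuk.
In particular, the Cayley graph of two random permutations has diameter of
order $n\log n$. We also prove that every set of at most $(n!)^{1-\eta}$
permutations expands by a constant factor, and that the spectral gap in an
irreducible representation of dimension $d$ is at least a constant times
$\log d/(n\log n)$.
\end{abstract}

\maketitle

\section{Introduction}

A pair of permutations $g,h\in S_n$ defines a way of shuffling $n$ cards,
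namely the random walk driven by
\begin{equation}
 \mu_{g,h}=\frac12\delta_{\id}
 +\frac18\left(\delta_g+\delta_{g^{-1}}+\delta_h+\delta_{h^{-1}}\right).
\end{equation}
Let $G=A_n$ if $g$ and $h$ are both even, and $G=S_n$ otherwise. Dixon
\cite{Di69} proved that almost every pair generates $G$. In $N$ steps the walk
can reach fewer than $2\cdot3^N$ arrangements, so no pair mixes in fewer than
$(1-o(1))\,n\log n/\log 3$ steps. Familiar examples are much slower. The
sliding puzzle on a torus with $n$ squares, for instance, is driven by two
moves and their inverses and has mixing time of order $n^2\log n$, by work of
Morris and Raymer \cite{MR13} and Chu and Hough \cite{CH19}. It is a
long-standing problem to determine how fast a typical pair mixes, see
\cite[Problem 8.11]{SC04} and \cite{HSZ15}. We show that the counting bound
gives the correct order.

Throughout, $g$ and $h$ are independent and uniform in $S_n$. An event holds
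\emph{with high probability} (w.h.p.) if its probability tends to $1$ as
$n\to\infty$.

\begin{theorem}\label{mixing_theorem}
There is an absolute constant $C$ such that the following holds w.h.p. Let
$p>0$, and let $\mu$ be any probability measure on $G$ which gives mass at
least $p$ to each of $\id$, $g$ and $h$. Then for all $N\geq Cp^{-2}n\log n$,
\begin{equation}
 \max_{x\in G}\left|\,|G|\,\mu^{*N}(x)-1\right|\leq\frac1n .
\end{equation}
In particular, the total variation and $\ell^\infty$ mixing times of
$\mu_{g,h}$ are of order $n\log n$.
\end{theorem}

Since $g$ and $h$ are both even with probability $\frac14$, the theorem also
holds for a random pair in $A_n$. Taking $\mu$ uniform on $\{\id,g,h\}$
determines the order of the diameter.

\begin{cor}\label{diameter_cor}
W.h.p.\ every element of $G$ is a product of $O(n\log n)$ factors, each equal
to $g$ or $h$. The Cayley graph of $G$ with respect to $g,h$ has diameter of
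order $\log|G|$.
\end{cor}

Theorem \ref{mixing_theorem} follows from an estimate in each irreducible
representation. For a partition $\lambda$ of $n$, let $V_\lambda$ be the
corresponding representation and $d_\lambda$ its dimension. Let
$\gap_\lambda(g,h)$ be one minus the largest eigenvalue of $\mu_{g,h}$ on
$V_\lambda$.

\begin{theorem}\label{gap_theorem}
There is an absolute constant $c>0$ such that w.h.p., for every partition
$\lambda$ of $n$,
\begin{equation}
 \gap_\lambda(g,h)\geq c\,\frac{\log d_\lambda}{n\log n}.
\end{equation}
\end{theorem}

The proof has two parts. The first shows that the Cayley graph expands on all
sets which are smaller than the group by a power.

\begin{theorem}\label{expansion_theorem}
For each $0<\eta<1$ there is $c(\eta)>0$ such that the following hold w.h.p.
\begin{enumerate}
\item Every $A\subset S_n$ with $|A|\leq n^{(1-\eta)n}$ satisfies
$|gA\setminus A|+|hA\setminus A|\geq c(\eta)|A|$.
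\item If $d_\lambda\geq n^{\eta n}$ then $\gap_\lambda(g,h)\geq c(\eta)$.
\end{enumerate}
\end{theorem}

The second part is deterministic. It shows that gaps in the smallest and in
the largest representations together control all of the others.

\begin{theorem}\label{comparison_theorem}
Fix $0<\delta<1$ and let $n$ be sufficiently large in terms of $\delta$. Let
$a,b\in S_n$ and $\gamma>0$. Suppose that the walk driven by $\mu_{a,b}$ on
$\lfloor n^\delta\rfloor$-tuples of distinct points has spectral gap at least
$\gamma$, and that $\gap_\nu(a,b)\geq\gamma$ whenever
$d_\nu\geq n^{\delta n/15}$. Then for every $\lambda$,
\begin{equation}
 \gap_\lambda(a,b)\geq 10^{-8}\,\gamma\,\frac{\log d_\lambda}{n\log n}.
\end{equation}
\end{theorem}

\subsection{Discussion of method}
The upper bounds in \cite{HSZ15} and \cite{CH19} write a 3-cycle as a word in
the generators and compare with the walk generated by all 3-cycles. For a
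random pair the known words have length at least of order $n$, and the
comparison loses the square of the length. Here we do not look for words of
small support. Permutations of small support arise instead as the difference
between two shuffles.

Let $\tau$ rotate one cycle of $g$, of length a small power of $n$. The pair
$(g,h\tau)$ is as likely as $(g,h)$. Shuffle two decks by the same word, one
with each pair, and watch their relative arrangement. Since $\tau$ commutes
with $g$, the moves $g$ and $hgh^{-1}$ are the same in both decks, and they
leave the relative arrangement unchanged. The move $h$ multiplies it by a
conjugate of $\tau$, and the first two moves randomize which conjugate this is.
If both decks were trapped in small, nearly invariant sets, then their relative
arrangement would have small entropy and yet would survive these
multiplications. We show that this is impossible. Using boundedly many decks
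proves Theorem \ref{expansion_theorem}.

To prove Theorem \ref{comparison_theorem}, take a nearly invariant vector
$f\in V_\lambda$ and form $f^{\otimes m}$ with $m$ of order
$n\log n/\log d_\lambda$. This multiplies the Dirichlet form by at most $m$.
Most of the space $V_\lambda^{\otimes m}$ consists of large representations,
and this can be detected from the action of the permutations of $n^\delta$
points. The gap on tuples implies that such a test cannot distinguish
$f^{\otimes m}$ from a random vector. Hence much of $f^{\otimes m}$ lies in
representations in which there is a gap.

\subsection{Related work}
For the diameter of the Cayley graph of a random pair, Babai and Hetyei
\cite{BH92} gave a quasi-polynomial bound, Babai and Hayes \cite{BH05} a
polynomial one, and Schlage-Puchta \cite{SP12} the bound $O(n^3\log n)$.
Helfgott, Seress and Zuk \cite{HSZ15} obtained $O(n^2(\log n)^c)$ for the
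diameter and $O(n^3(\log n)^c)$ for the mixing time. Kassabov \cite{K07}
constructed special generating sets of bounded size whose Cayley graphs are
expanders, and which therefore mix in order $n\log n$ steps.

In simple groups of Lie type and bounded rank, random pairs give expanders
\cite{BG08}, \cite{BGGT15}. Whether this is so in $S_n$ is a well known
question, see \cite{vH25}. Theorem \ref{mixing_theorem} gives the mixing time
and diameter which a positive answer would imply. It does not give a uniform
gap in representations of intermediate dimension, and we do not address
cut-off. Random pairs expand on $k$-tuples for fixed $k$ by \cite{FJRST98}.
Cassidy \cite{C24}, building on \cite{CGTV24}, extended this to $k$ a small
power of $n$, and his theorem is the main external input to our proof.

The passage from small sets to large representations combines the multiplicity
argument of Sarnak and Xue \cite{SX91} with the truncation used for the
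spectral profile \cite{GMT06}. The change $h\mapsto h\tau$ is a finite analogue
of Goldman's twist flows \cite{G86}. The relative arrangement plays a role
like that of the lamps in Erschler's isoperimetric bounds for wreath products
\cite{E03}. Liebeck, Shalev and Tiep \cite{LST21} showed that
$O(n\log n/\log d)$ tensor factors of a non-trivial irreducible representation
of $A_n$ of dimension $d$ suffice to reach every other one. We use the same
number of factors, but must follow one particular vector.

\section{Background and notation}\label{background_section}

All asymptotics are as $n\to\infty$, and $n$ is assumed large in terms of any
fixed parameters. Subscripts in $O_\eta(\cdot)$ show what the implied constant
may depend on. Permutations act on the left on $[n]=\{1,\dots,n\}$.
Representations are real and orthogonal, and $xf$ denotes the action of a group
element or group algebra element $x$ on a vector $f$. If $S_n$ acts on a finite
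set $\Omega$, it acts on $\ell^2(\Omega)$, with counting measure, by
$xf(\omega)=f(x^{-1}\omega)$.

For $a,b\in S_n$, let $P_{a,b}$ be the operator by which $\mu_{a,b}$ acts in a
given representation. It is symmetric, with $0\leq P_{a,b}\leq I$. Its
Dirichlet form is
\begin{equation}
 \sE_{a,b}(f)=\langle (I-P_{a,b})f,f\rangle
 =\frac18\left(\|af-f\|^2+\|bf-f\|^2\right).
\end{equation}
Thus $\gap_\lambda(a,b)$ is the minimum of $\sE_{a,b}$ over unit vectors of
$V_\lambda$.

Write $\ntr_W=\tr/\dim W$ for the normalized trace on a space $W$, and
$\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm. The \emph{spectral law} of a
symmetric operator is the law of a uniformly chosen eigenvalue, counted with
multiplicity.

A partition $\lambda$ is identified with its diagram, with row lengths
$\lambda_i$ and column lengths $\lambda'_j$. Besides Fourier inversion, Schur's
lemma, the branching rule and the hook length formula \cite{D88}, we use the
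following three facts.
\begin{enumerate}
\item[(R1)] For $z\in[n]$ let
\begin{equation}
 J^z=\frac1{n-1}\sum_{w\neq z}(z\ w).
\end{equation}
Choose a corner $(i',j')$ of $\lambda$ with probability
$d_{\lambda\setminus(i',j')}/d_\lambda$. The spectral law of $J^z$ on
$V_\lambda$ is the law of $\xi_\lambda=(j'-i')/(n-1)$. This is the usual
description of the Jucys--Murphy elements \cite{OV96}.
\item[(R2)] The corner in (R1) can be coupled with a uniformly chosen box
$(i,j)$ of $\lambda$ so that $i'\geq i$ and $j'\geq j$. Indeed, it has the law
of the end of the hook walk started from $(i,j)$ \cite{GNW79}.
\item[(R3)] We have $\sum_{\lambda:\,d_\lambda>1}d_\lambda^{-2}=O(n^{-2})$
\cite{LS04}.
\end{enumerate}

\subsection{Specific chains}
Three Markov chains are used. Set $g'=hgh^{-1}$.
\begin{itemize}
\item $(S_n,P_{g,h})$ is the shuffle itself.
\item $(\sX_k,P_{a,b})$ follows $k$ cards. Here $\sX_k$ is the set of
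$k$-tuples of distinct points of $[n]$.
\item $(S_n^{r+1},P_{g,g'})$ follows $r+1$ decks, applying the same
permutation to each of them on the left.
\end{itemize}

\begin{theorem}[Cassidy \cite{C24}, Section 1.2]\label{cassidy_theorem}
Fix $\alpha<\frac1{20}$, $\epsilon>0$, and an element $z$ of the group algebra
of the free group $F_2$. W.h.p., for all $1\leq k\leq n^\alpha$, the norm of
$z(g,h)$ on the orthogonal complement of the $S_n$-invariant vectors in
$(\bC^n)^{\otimes k}$ is within $\epsilon$ of the norm of $z$ on $\ell^2(F_2)$.
\end{theorem}

Say that $(a,b)$ \emph{expands on tuples} if $(\sX_k,P_{a,b})$ has spectral gap
at least $\frac1{20}$ for all $k\leq n^{1/25}$. In this case, for such $k$ and
all $y,y'\in\sX_k$,
\begin{equation}\label{tuple_mixing}
 \left|P_{a,b}^L(y,y')-\frac1{|\sX_k|}\right|\leq e^{-L/20}.
\end{equation}

\begin{lemma}\label{tuple_lemma}
W.h.p.\ both $(g,h)$ and $(g,g')$ expand on tuples.
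\end{lemma}

\begin{proof}
Regarded as words, each pair freely generates a subgroup of $F_2$. By Kesten's
theorem \cite{Ke59}, the corresponding operator has norm
$\frac12+\frac{\sqrt3}4<\frac{19}{20}$ on $\ell^2(F_2)$. Apply Theorem
\ref{cassidy_theorem}, noting that $\ell^2(\sX_k)$ embeds in
$(\bC^n)^{\otimes k}$.
\end{proof}

\section{Description of the twisted walks}

\begin{definition}
An \emph{$r$-star} consists of pairs $(g,h_0),\dots,(g,h_r)$ in $S_n$, with
$h_0=h$ and $h_j=h\tau_j$ for $1\leq j\leq r$, such that
\begin{enumerate}
\item each $\tau_j$ commutes with $g$;
\item the supports $C_j$ of the $\tau_j$ are disjoint, and
$n^{1/100}\leq|C_1|\leq\cdots\leq|C_r|\leq n^{1/50}$;
\item the pair $(g,g')$, where $g'=hgh^{-1}$, expands on tuples.
\end{enumerate}
\end{definition}

By (1), the element $g'$ is common to all pairs of the star:
\begin{equation}\label{common_element}
 h_jgh_j^{-1}=g',\qquad 0\leq j\leq r.
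\end{equation}

\begin{lemma}\label{star_lemma}
Fix $r$, and let $\sF_n\subset S_n\times S_n$ be sets which contain no
$r$-star. Then $\Prob((g,h)\in\sF_n)\to0$.
\end{lemma}

\begin{proof}
Let $K$ be the number of cycles of $g$ with length in $[n^{1/100},n^{1/50}]$.
Then $\E[K]$ is the sum of $1/\ell$ over the integers $\ell$ in this interval,
which tends to infinity, and $\E[K(K-1)]=\E[K]^2$. By Chebyshev's inequality,
$K\geq r$ w.h.p.

For each $g$ with $K\geq r$ choose $r$ such cycles $\zeta_1,\dots,\zeta_r$, in
order of increasing length. Say that $h$ is \emph{isolated in direction $j$} if
it is the only element $h'$ of the coset $h\langle\zeta_j\rangle$ with
$(g,h')\in\sF_n$. A coset has at most one such element. Hence the probability
that $h$ is isolated in some direction is at most $rn^{-1/100}$.

Suppose that $(g,h)\in\sF_n$, that $K\geq r$, that $(g,g')$ expands on tuples,
and that $h$ is isolated in no direction. For each $j$ there is then a power
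$\tau_j\neq\id$ of $\zeta_j$ with $(g,h\tau_j)\in\sF_n$. This power commutes
with $g$ and has the same support as $\zeta_j$, so $\sF_n$ contains an
$r$-star, a contradiction. The claim now follows from Lemma \ref{tuple_lemma}.
\end{proof}

The remaining arguments make no further use of the randomness of $g$ and $h$.

\section{The spectrum and small sets}

In this section $P=P_{a,b}$ and $\sE=\sE_{a,b}$. The first lemma says that a
nearly invariant function gives little weight to a set which the walk avoids at
a constant exponential rate. It is important that the coefficient of $\sE(F)$
does not depend on $L$.

\begin{lemma}\label{avoidance_lemma}
Let $S_n$ act on a finite set $\Omega$, and let $\sB\subset\Omega$. Suppose
that $P^L(\omega,\sB)\leq e^{-\kappa L}$ for all $\omega\in\Omega$, where
$L\geq1$ and $0<\kappa\leq1$. Then every unit vector $F\in\ell^2(\Omega)$
satisfies
\begin{equation}
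 \sum_{\omega\in\sB}F(\omega)^2\leq 2e^{-\kappa L/2}+\frac8\kappa\,\sE(F).
\end{equation}
\end{lemma}

\begin{proof}
The matrix $\one_\sB P^L\one_\sB$ is symmetric, has non-negative entries, and
has row sums at most $e^{-\kappa L}$. Its norm is therefore at most
$e^{-\kappa L}$. Let $\Pi$ be the spectral projection of $P$ on
$[1-\frac\kappa4,1]$. As $P\geq0$ and $1-\frac\kappa4\geq e^{-\kappa/2}$, we
have $\Pi\leq e^{\kappa L/2}P^L$. Hence
\begin{equation}
 \|\one_\sB\Pi\|^2=\|\one_\sB\Pi\one_\sB\|\leq e^{-\kappa L/2}.
\end{equation}
Also $\|F-\Pi F\|^2\leq\frac4\kappa\sE(F)$. The claim follows from
$\|\one_\sB F\|^2\leq2\|\one_\sB\Pi F\|^2+2\|F-\Pi F\|^2$.
\end{proof}

\begin{lemma}\label{multiplicity_lemma}
Let $0<\eta,\epsilon<1$. Suppose that $\sE(f)\geq\epsilon\|f\|^2$ for every
$f\in\ell^2(S_n)$ supported on at most $n^{(1-\eta/2)n}$ points. Then
$\gap_\lambda(a,b)\geq\eta\epsilon/24$ whenever $d_\lambda\geq n^{\eta n}$.
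\end{lemma}

\begin{proof}
Let $\phi_l=P^l\delta_{\id}$ and $t_l=\|\phi_l\|^2$. The sequence $t_l$ is
non-increasing, with $t_0=1$. Put $f=\max(\phi_l-t_l/4,0)$. Since $\phi_l$ is a
probability vector, $f$ is supported on at most $4/t_l$ points. Since
$f^2\geq\phi_l^2-t_l\phi_l/2$, we have $\|f\|^2\geq t_l/2$. Thus, as long as
$t_l\geq4n^{-(1-\eta/2)n}$,
\begin{equation}
 t_l-t_{l+1}=\langle(I-P^2)\phi_l,\phi_l\rangle\geq\sE(\phi_l)\geq\sE(f)
 \geq\frac\epsilon2\,t_l .
\end{equation}
It follows that $t_L\leq4n^{-(1-\eta/2)n}$ for
$L=\lceil2\epsilon^{-1}n\log n\rceil$. The representation $V_\lambda$ occurs
$d_\lambda$ times in $\ell^2(S_n)$, so
\begin{equation}
 d_\lambda\left(1-\gap_\lambda(a,b)\right)^{2L}\leq\tr P^{2L}=n!\,t_L
 \leq n^{\eta n/2}.
\end{equation}
As $L\leq3\epsilon^{-1}n\log n$, this gives
$1-\gap_\lambda(a,b)\leq e^{-\eta\epsilon/12}\leq1-\eta\epsilon/24$.
\end{proof}

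\section{The expansion of small sets, proof of Theorem \ref{expansion_theorem}}

The main result of this section is that at least one pair of every star expands
small sets.

\begin{proposition}\label{star_prop}
Let $0<\eta<1$ and $r=\lceil2/\eta\rceil$. There is $\epsilon=\epsilon(\eta)>0$
such that the following holds for all sufficiently large $n$. Let
$(g,h_0),\dots,(g,h_r)$ be an $r$-star, and let $f_0,\dots,f_r\in\ell^2(S_n)$
be unit vectors, each supported on at most $n^{(1-\eta)n}$ points. Then
$\sE_{g,h_j}(f_j)>\epsilon$ for some $j$.
\end{proposition}

\begin{proof}[Deduction of Theorem \ref{expansion_theorem}]
Let $\sF_n$ be the set of pairs $(a,b)$ for which some unit vector $f$
supported on at most $n^{(1-\eta)n}$ points has
$\sE_{a,b}(f)\leq\epsilon(\eta)$. By Proposition \ref{star_prop} and Lemma
\ref{star_lemma}, w.h.p.\ $(g,h)\notin\sF_n$. Part (1) follows because
$\sE_{g,h}(\one_A)=\frac14(|gA\setminus A|+|hA\setminus A|)$. Part (2) follows
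on replacing $\eta$ by $\eta/2$ and applying Lemma \ref{multiplicity_lemma}.
\end{proof}

In the rest of the section, assume that $\sE_{g,h_j}(f_j)\leq\epsilon\leq1$ for
all $j$. We derive a contradiction when $\epsilon$ is small. Set
$\beta=\eta/10$.

\subsection{The relative arrangement}
Let $\Omega=S_n^{r+1}$, with elements $\omega=(y_0,\dots,y_r)$. Think of
$y_j(u)$ as the position of card $u$ in deck $j$. The group $S_n$ acts on
$\Omega$ by $v\omega=(vy_0,\dots,vy_r)$. Define also the twisted move
\begin{equation}
 T\omega=(h_0y_0,\dots,h_ry_r).
\end{equation}
Let $F=f_0\otimes\cdots\otimes f_r$, and let $\pi=F^2$, a probability measure
on $\Omega$.

Each $f_j$ is moved by at most $\sqrt{8\epsilon}$ under $g$ and under $h_j$,
and hence by at most $3\sqrt{8\epsilon}$ under $g'$, by
(\ref{common_element}). So $F$ is moved by $O_\eta(\sqrt\epsilon)$ under each
of $g$, $g'$ and $T$. Therefore
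\begin{equation}\label{near_invariance}
 \sE_{g,g'}(F)=O_\eta(\epsilon),\qquad
 \max_{\sA\subset\Omega}\left|\pi(T^{-1}\sA)-\pi(\sA)\right|
 =O_\eta(\sqrt\epsilon).
\end{equation}

For $1\leq j\leq r$, the arrangement of deck $j$ relative to deck $0$ is
$\sigma_j(\omega)=y_0^{-1}y_j$. For $v\in S_n$,
\begin{equation}\label{sigma_moves}
 \sigma_j(v\omega)=\sigma_j(\omega),\qquad
 \sigma_j(T\omega)=\sigma_j(\omega)\,y_j^{-1}\tau_jy_j .
\end{equation}
Under $\pi$, the Shannon entropy of $(\sigma_1,\dots,\sigma_r)$ is at most that
of $\omega$, which is at most
\begin{equation}
 (r+1)(1-\eta)\,n\log n\leq r(1-5\beta)\,n\log n .
\end{equation}
By the chain rule there is an index $i$ with
\begin{equation}\label{entropy_deficit}
 H(\sigma_i\mid\sigma_1,\dots,\sigma_{i-1})\leq(1-5\beta)\,n\log n .
\end{equation}
Fix this $i$, and write $\tau=\tau_i$, $C=C_i$ and $s=|C|$.

The \emph{past} of a card $u\in[n]$ at $\omega$ consists of the permutations
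$\sigma_1,\dots,\sigma_{i-1}$ and the values $\sigma_i(1),\dots,\sigma_i(u-1)$.
Let $\sL_u(\omega)$ be the list of those values which $\sigma_i(u)$ takes with
conditional $\pi$-probability at least $n^{-(1-\beta)}$, given this past. If
the past has probability zero, let the list be empty. The list depends only on
the past, and
\begin{equation}\label{list_size}
 |\sL_u(\omega)|\leq n^{1-\beta}.
\end{equation}

Call $u$ \emph{predictable} at $\omega$ if
$\sigma_i(\omega)(u)\in\sL_u(\omega)$. By the chain rule, the entropy in
(\ref{entropy_deficit}) is at least $(1-\beta)\log n$ times the expected number
of unpredictable cards. That expectation is therefore at most $(1-4\beta)n$.
Let $U$ be the set of the $\lceil\beta n\rceil$ largest elements of $[n]$, and
let $B(\omega)$ be the set of predictable cards outside $U$. Then
$\E_\pi|B|\geq2\beta n$, so that
\begin{equation}\label{many_predictable}
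 \pi\left(|B|\geq\beta n\right)\geq\beta .
\end{equation}
By (\ref{sigma_moves}), $B(v\omega)=B(\omega)$ for all $v\in S_n$.

\subsection{Two estimates for the cards which are twisted}
Define
\begin{equation}
 Y(\omega)=\#\left\{c\in C:\ y_i^{-1}h_i(c)\in B(\omega),\
 y_i^{-1}h_i\tau(c)\in U\right\}.
\end{equation}
Thus
\begin{equation}\label{Y_after}
 Y(T\omega)=\#\left\{c\in C:\ y_i^{-1}(c)\in B(T\omega),\
 y_i^{-1}\tau(c)\in U\right\}
\end{equation}
counts certain cards at which $T$ has just changed $\sigma_i$, and which are
nevertheless predictable. We show that $Y$ should be large whenever $B$ is, and
that $Y\circ T$ should be small. Let
\begin{align}
 \sB_1&=\left\{\omega:\ |B(\omega)|\geq\beta n,\ Y(\omega)<\beta^2s/2\right\},\\
 \notag\sB_2&=\left\{\omega:\ Y(T\omega)\geq\beta^2s/2\right\}.
\end{align}
In the next two proofs $v$ is the outcome of $L_1$, respectively $L_2$, steps
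of the walk driven by $\mu_{g,g'}$. By symmetry $v^{-1}$ has the same law as
$v$, so (\ref{tuple_mixing}) applies to it.

\begin{lemma}\label{first_event_lemma}
Let $L_1=\lceil100\log n\rceil$. For every $\omega\in\Omega$,
\begin{equation}
 P_{g,g'}^{L_1}(\omega,\sB_1)\leq n^{-1/200}.
\end{equation}
\end{lemma}

\begin{proof}
The set $B=B(\omega)$ does not change along the walk, so we may assume that
$|B|\geq\beta n$. The variable $Y(v\omega)$ is the sum over $c\in C$ of the
indicators of the events
\begin{equation}
 v^{-1}(h_ic)\in y_iB\quad\text{and}\quad v^{-1}(h_i\tau c)\in y_iU .
\end{equation}
By (\ref{tuple_mixing}), the image under $v^{-1}$ of a tuple of at most four
distinct points is within $1/n$ of uniform in total variation. Put
$p=|B||U|/n^2\geq\beta^2$. Since $\tau c\neq c$, each indicator has mean
$p+O(1/n)$. The indicators for $c$ and $c'$ have covariance $O(1/n)$ unless
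$c'\in\{c,\tau c,\tau^{-1}c\}$. Thus $Y(v\omega)$ has mean $ps+o(1)$ and
variance $O(s)$. By Chebyshev's inequality the probability in question is
$O_\eta(1/s)$, and $s\geq n^{1/100}$.
\end{proof}

\begin{lemma}\label{second_event_lemma}
Let $L_2=\lceil20rs\log n\rceil$. For every $\omega\in\Omega$,
\begin{equation}
 P_{g,g'}^{L_2}(\omega,\sB_2)\leq n^{-\beta^3s/3}.
\end{equation}
\end{lemma}

\begin{proof}
Let $C^*=C_1\cup\cdots\cup C_i$ and $k=|C^*|$. The supports are ordered by
size, so $k\leq rs\leq n^{1/25}$. For $j\leq i$ and $c\in C_j$ put
$u_c=y_j^{-1}v^{-1}(c)$. The family $(u_c)_{c\in C^*}$ determines the
restriction of $v^{-1}$ to $C^*$. By (\ref{tuple_mixing}) and
$|\sX_k|\geq n^k/2$, it takes any given value with probability at most
$3n^{-k}$.

By (\ref{sigma_moves}), for $j\leq i$ we have
$\sigma_j(Tv\omega)=\sigma_j(\omega)\theta_j$, where $\theta_j$ sends $u_c$ to
$u_{\tau_jc}$ for $c\in C_j$ and fixes every other card. By (\ref{Y_after}), if
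$v\omega\in\sB_2$ then
\begin{equation}
 D=\left\{c\in C:\ u_c\in B(Tv\omega),\ u_{\tau c}\in U\right\}
\end{equation}
has at least $\beta^2s/2$ elements. The sets $D$ and $\tau D$ are disjoint,
because $B(Tv\omega)$ and $U$ are. We count the families $(u_c)$ for which this
occurs.

First choose $D$, in at most $2^s$ ways. Next choose $u_c$ for all
$c\in C^*\setminus\tau D$, in at most $n^{k-|D|}$ ways. This determines
$\theta_1,\dots,\theta_{i-1}$. The entries not yet chosen all lie in $U$, so it
also determines $\theta_i(u)$ for every card $u\notin U$ other than the cards
$u_c$ with $c\in D$.

Finally, choose $u_{\tau c}=\theta_i(u_c)$ for $c\in D$, in increasing order of
$u_c$. Every card $u<u_c$ lies outside $U$. Hence, when $c$ is reached,
$\theta_i(u)$ is known for all $u<u_c$. The past of $u_c$ at $Tv\omega$ is then
known, and so is its list. Since $u_c$ is predictable,
\begin{equation}
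 \sigma_i(\omega)(u_{\tau c})\in\sL_{u_c}(Tv\omega).
\end{equation}
By (\ref{list_size}), this leaves at most $n^{1-\beta}$ choices for
$u_{\tau c}$.

The number of families is thus at most $2^sn^{k-\beta^3s/2}$. Their total
probability is at most $3\cdot2^sn^{-\beta^3s/2}\leq n^{-\beta^3s/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{star_prop}]
By Lemmas \ref{first_event_lemma} and \ref{second_event_lemma}, Lemma
\ref{avoidance_lemma} applies to $\sB_1$ with $L=L_1$, $\kappa=10^{-5}$, and to
$\sB_2$ with $L=L_2$, $\kappa=\beta^3/(63r)$. In both cases
$\kappa L\to\infty$. Hence, by (\ref{near_invariance}),
\begin{equation}
 \pi(\sB_1)+\pi(\sB_2)\leq o(1)+O_\eta(\epsilon).
\end{equation}
Let $\sA=\{Y\geq\beta^2s/2\}$, so that $\sB_2=T^{-1}\sA$. By
(\ref{many_predictable}) and (\ref{near_invariance}),
\begin{equation}
 \beta\leq\pi(\sB_1)+\pi(\sA)
 \leq\pi(\sB_1)+\pi(\sB_2)+O_\eta(\sqrt\epsilon)
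 \leq o(1)+O_\eta(\sqrt\epsilon).
\end{equation}
This is false when $\epsilon$ is small in terms of $\eta$ and $n$ is large.
\end{proof}

\section{Tensor powers and comparison, proof of Theorem \ref{comparison_theorem}}

Throughout this section $0<\delta<1$ is fixed, $k=\lfloor n^\delta\rfloor$ and
$q=k-1$.

\subsection{Dimension and contents}
We first relate $d_\lambda$ to the size of the variable $\xi_\lambda$ in (R1).
Define
\begin{equation}
 Z(\xi)=-\log\max\left(|\xi|,\frac2n\right),
\end{equation}
so that $0\leq Z(\xi)\leq\log n$ for $|\xi|\leq1$.

\begin{lemma}\label{content_lemma}
Let $\lambda$ be a partition of $n$.
\begin{enumerate}
\item We have $\log d_\lambda\leq5n\,\E[Z(\xi_\lambda)]$.
\item If $\Prob(|\xi_\lambda|\leq n^{-\delta/5})\geq\frac12$, then
$d_\lambda\geq n^{\delta n/15}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the coupling (R2) in both parts.

(1) Transposing if necessary, assume that $\lambda_1\geq\lambda_1'$. For a box
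$(i,j)$ let $M(i,j)=\max(\lambda_i,\lambda_j')/n$, which is at least $2/n$. A
corner with $i'\geq i$ and $j'\geq j$ has $j'\leq\lambda_i$ and
$i'\leq\lambda'_j$. Hence $|\xi_\lambda|\leq M(i,j)$, and it suffices to show
that
\begin{equation}\label{dimension_product}
 d_\lambda\leq\prod_{(i,j)\in\lambda}M(i,j)^{-5}.
\end{equation}

Divide the boxes into weighted classes. The first row is one class, of weight
$\lambda_1$. A box with $i\geq2$ and $\lambda_i\geq\lambda'_j$ goes into a
class for row $i$, of weight $\lambda_i/2$. Any other box goes into a class for
its column $j$, of weight $(\lambda'_j-1)/2$. The weights of the classes sum to
at most $n$. A standard tableau is determined by the set of entries in each
class. So, by the multinomial theorem, $d_\lambda$ is at most the product over
boxes of $n/w$, where $w$ is the weight of the class of the box.

In the first row $n/w=M^{-1}$. Elsewhere $w\geq nM/4$, and
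$M\leq\frac{n+1}{2n}\leq\frac23$, so that $n/w\leq4/M\leq M^{-5}$. This proves
(\ref{dimension_product}).

(2) Let $t=2n^{1-\delta/5}$. If $\max(i,j)>t$, then $\max(i',j')>t$ and
$\min(i',j')\leq n/t$, whence $|\xi_\lambda|>n^{-\delta/5}$. So the boxes with
$i,j\leq t$ form a diagram of some size $n'\geq n/2$. Its hook lengths are at
most $2t$. By the branching rule and the hook length formula,
\begin{equation}
 d_\lambda\geq\frac{n'!}{(2t)^{n'}}
 \geq\left(\frac{n^{\delta/5}}{8e}\right)^{n/2}\geq n^{\delta n/15}.
\end{equation}
\end{proof}

\subsection{A local test for large dimension}
Regard $S_k$ as the permutations of $\{0,\dots,q\}$. A tuple
$y=(y_0,\dots,y_q)\in\sX_k$ gives an embedding $\iota_y:S_k\to S_n$, which
extends to the group algebras. Let $J=\frac1q\sum_{j=1}^q(0\ j)\in\bR[S_k]$.
Let $\Theta\in\bR[S_k]$ be the polynomial in $J$ which acts as the spectral
projection of $J$ on $\{t:|t|>q^{-1/4}\}$. Write
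\begin{equation}
 J_y=\iota_y(J)=\frac1q\sum_{j=1}^q(y_0\ y_j),\qquad
 \Theta_y=\iota_y(\Theta).
\end{equation}
The elements $\Theta_y$ are conjugate to one another, so their traces do not
depend on $y$.

\begin{lemma}\label{test_lemma}
If $\ntr_{V_\nu}(\Theta_y)\leq\frac14$, then $d_\nu\geq n^{\delta n/15}$.
\end{lemma}

\begin{proof}
Work on $V_\nu$, and let $t$ be the normalized trace of a 3-cycle. The element
$J^{y_0}$ is the average of the conjugates of $J_y$ by the stabilizer of $y_0$,
and it commutes with that stabilizer. Hence
$\ntr(J_yJ^{y_0})=\ntr((J^{y_0})^2)$, and
\begin{equation}
 \ntr\left((J_y-J^{y_0})^2\right)=\ntr(J_y^2)-\ntr\left((J^{y_0})^2\right)
 =\left(\frac1q-\frac1{n-1}\right)(1-t)\leq\frac2q .
\end{equation}
Couple the two spectral laws by Lemma \ref{matrix_lemma}(1). By Markov's
inequality,
\begin{equation}
 \Prob\left(|\xi_\nu|>2q^{-1/4}\right)\leq\frac14+2q^{-1/2}\leq\frac12 .
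\end{equation}
Since $2q^{-1/4}\leq n^{-\delta/5}$, Lemma \ref{content_lemma}(2) applies.
\end{proof}

\begin{lemma}\label{tensor_lemma}
Let $d_\lambda>1$, let $m\geq1000\,n\log n/\log d_\lambda$, and let $S_n$ act
diagonally on $W=V_\lambda^{\otimes m}$. Then
$\ntr_W(\Theta_y)\leq\frac1{25}$.
\end{lemma}

\begin{proof}
Let $J^{(l)}$ be $J^{y_0}$ acting on the $l$th tensor factor alone. These $m$
operators commute, and their joint spectral law is that of independent copies
$\xi_1,\dots,\xi_m$ of $\xi_\lambda$. Let $Q$ be their joint spectral
projection on the event $\sA=\{\sum_lZ(\xi_l)\geq\log n\}$. By Lemma
\ref{content_lemma}(1), the sum $\sum_lZ(\xi_l)$ has mean at least $200\log n$.
Its variance is at most $\log n$ times its mean. By Chebyshev's inequality,
\begin{equation}
 \ntr_W(I-Q)\leq\frac1{50}.
\end{equation}

Let $x=(y_0\ w)(y_0\ w')$, where $y_0,w,w'$ are distinct. The average of $x$
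over all such $w,w'$ is $\Gamma(J^{y_0})$, where
\begin{equation}
 \Gamma(\xi)=\frac{(n-1)\xi^2-1}{n-2}.
\end{equation}
For $|\xi|\leq1$ we have $-\frac1{n-2}\leq\Gamma(\xi)\leq\xi^2$, so
$|\Gamma(\xi)|\leq e^{-Z(\xi)}$. The possible $x$ are conjugate under the
stabilizer of $y_0$. Hence, for any function $\psi$,
\begin{equation}
 \ntr_{V_\lambda}\left(\psi(J^{y_0})\,x\right)
 =\E\left[\psi(\xi_\lambda)\Gamma(\xi_\lambda)\right].
\end{equation}
Now $Q$ is a sum of tensor products of spectral projections of $J^{y_0}$.
Therefore
\begin{equation}
 \left|\ntr_W(Qx)\right|
 =\left|\E\left[\one_\sA\prod_{l=1}^m\Gamma(\xi_l)\right]\right|\leq\frac1n .
\end{equation}
Expanding the square gives $\ntr_W(QJ_y^2)\leq\frac1q+\frac1n\leq\frac2q$.
Since $\Theta_y\leq q^{1/2}J_y^2$ and $\Theta_y\leq I$,
\begin{equation}
 \ntr_W(\Theta_y)\leq q^{1/2}\,\ntr_W(QJ_y^2)+\ntr_W(I-Q)
 \leq2q^{-1/2}+\frac1{50}\leq\frac1{25}.
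\end{equation}
\end{proof}

\subsection{Nearly invariant vectors}
The next lemma replaces the trace in Lemma \ref{tensor_lemma} by the value at a
single vector. This is where the gap on tuples is used.

\begin{lemma}\label{vector_lemma}
Suppose that $(\sX_k,P_{a,b})$ has spectral gap at least $\gamma$. Let
$f\in V_\lambda$ be a unit vector, let $m\geq1$, and let
$F=f^{\otimes m}\in W=V_\lambda^{\otimes m}$. Then, for $y$ uniform in $\sX_k$,
\begin{equation}
 \left|\E_y\langle\Theta_yF,F\rangle-\ntr_W(\Theta_y)\right|
 \leq4\sqrt{\frac{m\,\sE_{a,b}(f)}\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
Define $A_y:\ell^2(S_k)\to V_\lambda$ by $A_y\delta_x=(k!)^{-1/2}\iota_y(x)f$,
and let $M_y=(A_y^*A_y)^{1/2}$. Then $M_y$ is positive semidefinite, with
$\|M_y\|_{\HS}=1$. Let $R(z)\delta_x=\delta_{xz^{-1}}$ be the right regular
representation of $S_k$. For $z\in S_k$,
\begin{equation}\label{state_identity}
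 \tr\left(M_y^2R(z)\right)
 =\sum_{x\in S_k}\langle A_y\delta_{xz^{-1}},A_y\delta_x\rangle
 =\langle\iota_y(z)f,f\rangle .
\end{equation}

Since $\iota_{ay}(x)=a\,\iota_y(x)\,a^{-1}$, we have
$\|a^{-1}A_{ay}-A_y\|_{\HS}=\|af-f\|$. By Lemma \ref{matrix_lemma}(2),
\begin{equation}
 \|M_{ay}-M_y\|_{\HS}^2\leq2\|af-f\|^2,
\end{equation}
and likewise with $b$ in place of $a$. Apply the spectral gap inequality on
$\sX_k$ to each matrix entry of $M_y$. For independent uniform $y,y'$ this
gives
\begin{equation}\label{poincare}
 \E\|M_y-M_{y'}\|_{\HS}^2\leq\frac4\gamma\,\sE_{a,b}(f).
\end{equation}

Let $y,y^1,\dots,y^m$ be independent and uniform in $\sX_k$, and put
\begin{equation}
 M=M_y^{\otimes m},\qquad M'=M_{y^1}\otimes\cdots\otimes M_{y^m}.
\end{equation}
The numbers $t_l=\tr(M_yM_{y^l})$ lie in $[0,1]$. Hence, by (\ref{poincare}),
\begin{equation}\label{tensor_distance}
 \E\|M-M'\|_{\HS}^2=\E\Big[2-2\prod_lt_l\Big]\leq\sum_l\E[2-2t_l]
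 \leq\frac{4m}\gamma\,\sE_{a,b}(f).
\end{equation}

By Schur's lemma, the mean of (\ref{state_identity}) over $y$ is
$\ntr_{V_\lambda}(\iota_y(z))$. So for $z\in S_k$,
\begin{align}
 \tr\left(M^2R(z)^{\otimes m}\right)&=\langle\iota_y(z)F,F\rangle,\\
 \notag\E\tr\left(M'^2R(z)^{\otimes m}\right)&=\ntr_W(\iota_y(z)).
\end{align}
By linearity these identities hold with $z$ replaced by $\Theta$, and
$R(z)^{\otimes m}$ by the orthogonal projection $\Pi$ through which $\Theta$
acts in the representation $R^{\otimes m}$. Finally,
\begin{equation}
 \left|\tr(M^2\Pi)-\tr(M'^2\Pi)\right|
 =\left|\,\|\Pi M\|_{\HS}^2-\|\Pi M'\|_{\HS}^2\right|\leq2\|M-M'\|_{\HS}.
\end{equation}
Take expectations and apply (\ref{tensor_distance}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison_theorem}]
We may assume that $d_\lambda>1$. Let
\begin{equation}
 m=\left\lceil\frac{1000\,n\log n}{\log d_\lambda}\right\rceil
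 \leq\frac{2000\,n\log n}{\log d_\lambda}.
\end{equation}
It suffices to show that no unit vector $f\in V_\lambda$ has
$m\,\sE_{a,b}(f)\leq10^{-4}\gamma$. Suppose that one does, and let
$F=f^{\otimes m}$. Since $1-t^m\leq m(1-t)$ for $|t|\leq1$, we have
$\|aF-F\|^2\leq m\|af-f\|^2$, and likewise for $b$. Thus
\begin{equation}\label{small_form}
 \sE_{a,b}(F)\leq10^{-4}\gamma .
\end{equation}

Write $F=\sum_\nu F_\nu$ as a sum of isotypic components. The element
$\E_y[\Theta_y]$ is central in $\bR[S_n]$, so it acts on $V_\nu$ as the scalar
$\ntr_{V_\nu}(\Theta_y)$. By Lemmas \ref{tensor_lemma} and \ref{vector_lemma},
\begin{equation}
 \sum_\nu\|F_\nu\|^2\,\ntr_{V_\nu}(\Theta_y)=\E_y\langle\Theta_yF,F\rangle
 \leq\frac1{25}+\frac1{25}<\frac18 .
\end{equation}
Hence the $\nu$ with $\ntr_{V_\nu}(\Theta_y)\leq\frac14$ carry at least half of
$\sum_\nu\|F_\nu\|^2=1$. By Lemma \ref{test_lemma} each such $\nu$ has
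$d_\nu\geq n^{\delta n/15}$, and so $\gap_\nu(a,b)\geq\gamma$. Therefore
\begin{equation}
 \sE_{a,b}(F)=\sum_\nu\sE_{a,b}(F_\nu)\geq\frac\gamma2,
\end{equation}
which contradicts (\ref{small_form}).
\end{proof}

\section{The mixing time upper bound, proof of Theorems \ref{mixing_theorem}
and \ref{gap_theorem}}

\begin{proof}[Proof of Theorem \ref{gap_theorem}]
Take $\delta=\frac1{25}$ and $\eta=\frac\delta{15}$. By Lemma \ref{tuple_lemma}
and Theorem \ref{expansion_theorem}(2), w.h.p.\ the pair $(g,h)$ satisfies the
hypotheses of Theorem \ref{comparison_theorem} with the absolute constant
$\gamma=\min(\frac1{20},c(\eta))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing_theorem}]
Assume that $\id,g,h$ are distinct and that the conclusion of Theorem
\ref{gap_theorem} holds. Let $\hat\mu(\lambda)$ be the operator by which $\mu$
acts on $V_\lambda$. For a unit vector $f\in V_\lambda$,
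\begin{equation}
 \|\hat\mu(\lambda)f\|^2=1-\frac12\sum_{x,x'}\mu(x)\mu(x')\|xf-x'f\|^2
 \leq1-8p^2\,\sE_{g,h}(f).
\end{equation}
Hence $\|\hat\mu(\lambda)\|\leq\exp(-4p^2\gap_\lambda(g,h))$. Let
$C=\max(1,1/c)$ and $N\geq Cp^{-2}n\log n$. Then
\begin{equation}
 \|\hat\mu(\lambda)^N\|\leq d_\lambda^{-4}.
\end{equation}

By Fourier inversion on $S_n$, for $x\in G$,
\begin{equation}
 n!\,\mu^{*N}(x)=\sum_\lambda d_\lambda
 \tr_{V_\lambda}\left(x^{-1}\hat\mu(\lambda)^N\right).
\end{equation}
The terms with $d_\lambda>1$ contribute at most
$\sum d_\lambda^{-2}=O(n^{-2})$ in absolute value, by (R3). The trivial
representation contributes $1$. If $G=A_n$, the sign representation also
contributes $1$. If $G=S_n$, its gap is at least $\frac12$, so it contributes
at most $e^{-2p^2N}\leq n^{-2n}$ in absolute value. In either case
$|G|\,\mu^{*N}(x)=1+O(n^{-2})$, uniformly in $x\in G$.

The measure $\mu_{g,h}$ is covered by $p=\frac18$, and the lower bound for its
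mixing time is the counting bound of the introduction.
\end{proof}

\appendix

\section{Matrix inequalities}

We include proofs of the two matrix estimates used above. The second is due to
Araki and Yamagami \cite{AY81}. Write $|A|=(A^*A)^{1/2}$.

\begin{lemma}\label{matrix_lemma}
The following hold for real matrices.
\begin{enumerate}
\item If $X$ and $X'$ are symmetric and of the same size, then their spectral
laws have a coupling $(\xi,\xi')$ with $\E[(\xi-\xi')^2]=\ntr((X-X')^2)$.
\item If $A$ and $A'$ have the same shape, then
$\big\||A|-|A'|\big\|_{\HS}^2\leq2\|A-A'\|_{\HS}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(u_i)$ and $(u_j')$ be orthonormal eigenbases of the $d\times d$ matrices
$X$ and $X'$, with eigenvalues $x_i$ and $x_j'$. For any real function $\psi$,
\begin{equation}\label{hs_identity}
 \|\psi(X)-\psi(X')\|_{\HS}^2
 =\sum_{i,j}\left(\psi(x_i)-\psi(x_j')\right)^2\langle u_i,u_j'\rangle^2 .
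\end{equation}
The weights $\langle u_i,u_j'\rangle^2/d$ form a probability measure with
uniform marginals. Taking $\psi(t)=t$ proves (1).

Comparing the cases $\psi(t)=|t|$ and $\psi(t)=t$ of (\ref{hs_identity}) gives
$\big\||X|-|X'|\big\|_{\HS}\leq\|X-X'\|_{\HS}$. Apply this to
\begin{equation}
 X=\begin{pmatrix}0&A^*\\A&0\end{pmatrix},\qquad
 X'=\begin{pmatrix}0&A'^*\\A'&0\end{pmatrix}.
\end{equation}
The upper left blocks of $|X|$ and $|X'|$ are $|A|$ and $|A'|$, which proves
(2).
\end{proof}

\end{document}
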